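\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Supp}{\mathrm{Supp}}
\renewcommand{\Re}{\mathrm{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Poles and Siegel-Weil type identities]{Poles and Siegel-Weil type identities for symplectic and odd orthogonal groups related to parabolic induction from the discrete spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
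\maketitle

\begin{abstract}
We study Eisenstein series on split symplectic and odd orthogonal groups, induced from a Speh representation and an arbitrary square-integrable automorphic representation. An explicit polynomial, read off from the Arthur parameter, clears all their poles in the closed right half-plane. It is optimal in a wide range of cases, and poles of every order occur. We prove identities of Siegel-Weil type for all the polar coefficients. At a pole of the largest permitted order, the leading term is square-integrable, or is the value of another Eisenstein series at a point of holomorphy.
\end{abstract}

\section{Introduction}

Throughout, $F$ is a number field with adele ring $\BA$, and $G_n$ runs through one of the two towers of split groups $\Sp_{2n}$, $\SO_{2n+1}$. We write $\Delta(\rho,d)$ for the Speh representation of length $d$ attached to a unitary cuspidal representation $\rho$ of a general linear group. Call the pair $(\rho,d)$ \emph{good} if $\rho$ is self-dual and $\rho\boxtimes S_d$ has the type, orthogonal or symplectic, of the dual group of $G_n$. Thus a self-dual $\rho$ forms good pairs either with all odd $d$ or with all even $d$.

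Let $\Theta$ be an irreducible, square-integrable, automorphic representation of $G_{n_0}(\BA)$. It has an Arthur parameter $\psi=\sum_i(\rho_i,d_i)$. This is a sum of distinct good pairs, such that the Satake parameters of $\Theta$ transfer to those of $\times_i\Delta(\rho_i,d_i)$ at almost all places. This is \cite[Theorem 1.5.2]{A13}, whose remaining inputs were supplied in \cite{AGIKMS}, \cite{HD26}. We use nothing else from the classification. Denote by $\CA^2(\psi)$ the space of square-integrable automorphic forms with parameter $\psi$.

Let $\tau$ be a cuspidal representation of $\GL_r(\BA)$, with central character trivial on $\BR_{>0}$. Let $E(f,s)$ be the Eisenstein series on $G_n(\BA)$, $n=rb+n_0$, attached to a flat $K$-finite section $f$ of
$$
I(s)=\Delta(\tau,b)|\det\cdot|^s\rtimes\Theta .
$$
Put $p_{b,d}(s)=\prod_{i=0}^{\min(b,d)-1}(s-\frac{b+d}{2}+i)$, and
\begin{equation}\label{q}
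q(s)=\prod_{(\tau,d)\in\psi}p_{b,d}(s)\prod_{\substack{1\le j\le b\\(\tau,b+j)\ \mathrm{good}}}\Big(s-\frac j2\Big).
\end{equation}

\begin{thm}\label{A}
For all $\tau,b,\Theta,f$, the function $q(s)E(f,s)$ is holomorphic for $\Re(s)\ge0$.
\end{thm}

We next describe the polar coefficients. Fix $s_0>0$ and put $u=s_0-\frac{b-1}{2}$, $y=s_0+\frac{b-1}{2}$. Assume that $(\tau,2y+1)$ is good, as it is at every zero of $q$. Let $c$ be the order of $q$ at $s_0$, and write $E(f,s)=\sum_kE_k(f)(s-s_0)^k$. For $u'\le y'$ in $y+\BZ$, set
$$
[u',y']=\Delta(\tau,y'-u'+1)|\det\cdot|^{\frac{u'+y'}{2}},\qquad \partial[u',y']=(\tau,2y'+1)+(\tau,1-2u').
$$
The second expression is a formal sum, in which $(\tau,0)=0$ and $(\tau,-d)=-(\tau,d)$. Let
$$
J=\Big\{\frac{d-1}{2}:(\tau,d)\in\psi\Big\},\qquad x=\max(-u,u-1).
$$
The points of $J$ cut $(x,y]$ into intervals $(a,a']$, which we call \emph{gaps}. The first gap is \emph{frozen} if $u\ge1$ and $x\notin J$. All other gaps are \emph{free}. The first product in \eqref{q} vanishes at $s_0$ once for each $k\in J$ with $-k<u\le k+1\le y$. The second vanishes exactly when $u\le\frac12$. Hence there are $c$ free gaps.

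Let $\Sigma$ be a set of free gaps. Let $\overline\Sigma$ be the union of these gaps and of the frozen gap, if there is one. To a connected component $(a,a']$ of $\overline\Sigma$ attach $[-a,a']$ if $a>x$, and $[u,a']$ if $a=x$. Apply $\partial$ to each member of this list, and subtract the results from $\psi+\partial[u,y]$. In the difference, every pair has coefficient $0$, $1$ or $2$. The coefficient $2$ can occur only for $(\tau,2a+1)$ with $a\in\{x,y\}$, and then we add $[-a,a]$ to the list. The pairs with coefficient $1$ form a parameter $\psi_\Sigma$. Order the list $\Delta_1,\dots,\Delta_h$ by decreasing midpoints, and put
$$
I_\Sigma(z)=\Delta_1|\cdot|^{z_1}\times\cdots\times\Delta_h|\cdot|^{z_h}\rtimes\CA^2(\psi_\Sigma).
$$
Let $E^\Sigma(f',z)$ be the corresponding Eisenstein series; if $h=0$, it is $f'$ itself. Let $\CL_\Sigma$ be the span of all its Laurent coefficients at $z=0$. Denote by $E^\Sigma_k(f')$ the coefficient of $t^k$ in $E^\Sigma(f',(t,\dots,t))$.

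\begin{thm}\label{B}
For each $\Sigma$, the function $E^\Sigma(f',(t,\dots,t))$ is defined and has a pole of order at most $|\Sigma|$ at $t=0$. There are equivariant maps $f\mapsto f_\Sigma$ from $I(s_0)$ to $I_\Sigma(0)$ with the following properties.

1. For every $\Sigma$,
\begin{equation}\label{first}
E_{-c}(f)=E^\Sigma_{-|\Sigma|}(f_\Sigma).
\end{equation}

2. For $1\le k\le c$,
\begin{equation}\label{higher}
E_{-k}(f)\equiv\sum_{|\Sigma|=c-k}E^\Sigma_0(f_\Sigma)\quad\text{modulo}\ \sum_{|\Sigma|<c-k}\CL_\Sigma .
\end{equation}
\end{thm}

The section $f_\Sigma$ is an explicit part of a constant term; see \eqref{fS}. The case $\Sigma=\emptyset$ shows that $E_{-c}(f)$ is square-integrable, or is the value of an Eisenstein series at a point of holomorphy. No derivatives occur.

The bound of Theorem \ref{A} is attained for the representations that we call \emph{principal}. These are the $\Theta$ for which the part of the constant term with antidominant exponent has a nonzero Whittaker coefficient along the Levi subgroup; the precise definition is in Section \ref{S5}. Globally generic cuspidal representations are principal. Write $L^*(\frac12,\rho\times\rho')\ne0$ if the partial $L$-function $L^S(\frac12,\rho\times\rho')$ is nonzero for all large finite sets of places $S$.

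\begin{thm}\label{C}
1. Assume that $\Theta$ is principal, and that $L^*(\frac12,\tau\times\rho)\ne0$ for all $(\rho,d)\in\psi$ with $d\not\equiv2y+1 \pmod 2$. Then $E_{-c}(f)$ is nonzero, and principal, for some $f$.

2. Let $\psi$ be a discrete Arthur parameter for $G_{n_0}$. Assume that $L^*(\frac12,\rho\times\rho')\neq0$ for all $(\rho,d),(\rho',d')\in\psi$ with $d\not\equiv d'\pmod 2$. Then $\CA^2(\psi)$ contains a principal representation.
\end{thm}

For example, in the orthogonal tower, $\psi=(1,2)+(1,4)+\cdots+(1,2c-2)$ and $[u,y]=[\frac12,c-\frac12]$ give a pole of order exactly $c$.

Theorem \ref{A} controls all the Eisenstein series in the spectral decomposition of $G_n$. Let $\tau_1,\dots,\tau_h$ be as $\tau$ above, and let $q_j$ be the polynomial \eqref{q} for $(\tau_j,b_j)$.

\begin{cor}\label{D}
The Eisenstein series attached to $\times_j\Delta(\tau_j,b_j)|\cdot|^{s_j}\rtimes\Theta$ becomes holomorphic on $\Re(s_1)\ge\dots\ge\Re(s_h)\ge0$ after multiplication by
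$$
\prod_jq_j(s_j)\prod_{i<j,\ \tau_i\cong\tau_j}p_{b_i,b_j}(s_i-s_j)\prod_{i<j,\ \tau_i\cong\tilde\tau_j}p_{b_i,b_j}(s_i+s_j).
$$
\end{cor}

The model for Theorem \ref{B} is the work of Kudla and Rallis \cite{KR94}. Take $\tau$ and $\Theta$ trivial, $G_n=\Sp_{2n}$, $\frac{n+1}{2}<b<n$ and $s_0=\frac{b-1}{2}$. Then $c=2$. One of the two gaps gives the series induced from $|\det_{\GL_{n-b+1}}|^s$, and the other gives the Siegel series. So \eqref{first} gives their relations between a double pole and two simple poles. The case $k=1$ of \eqref{higher} has the form of the second term identity of Gan, Qiu and Takeda \cite{GQT14}.

Ginzburg and Soudry proposed an analogue of the Kudla-Rallis formula for Speh representations \cite{GS22}. They proved identities of this kind on general linear groups in \cite{GS26}, which was our starting point. In the symplectic tower, assume that $L(s,\tau,\wedge^2)$ has a pole at $s=1$ and that $L(\frac12,\tau)\ne0$. Let $E^{(m)}$ be the Siegel series induced from $\Delta(\tau,m)$, and let $\Theta_m$ be the space of its residues at $s=\frac m2$. For $1\le\ell<m$, let $\CR_\ell$ be the space of leading terms at $s=\frac\ell2$ of the series attached to $\Delta(\tau,\ell)|\cdot|^s\rtimes\Theta_{m-\ell}$. In \cite{GS22}, for $r=2$, a regularized kernel integral is identified with a residue of this series, and is conjectured to be a residue or a value of $E^{(m)}$. We obtain this relation between the two Eisenstein series for all $r$.

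\begin{cor}\label{E}
The pole at $s=\frac\ell2$ is double if $2\ell>m$, and simple otherwise. If $2\ell\ne m$, then $\CR_\ell=\CR_{m-\ell}$, and each element of this space is a residue of $E^{(m)}$ at $s=|\ell-\frac m2|$. If $2\ell=m$, each element of $\CR_\ell$ is a value of $E^{(m)}$ at $s=0$.
\end{cor}

Several cases of Theorem \ref{A} were studied before. Jiang, Liu and Zhang \cite{JLZ13} located the possible poles of the normalized series when $\Theta$ is cuspidal and generic; these poles are simple. M{\oe}glin \cite{M11} studied $b=1$ and general $\Theta$ through local intertwining operators, under restrictions at the archimedean places. Hegde \cite{H26} determined the poles of the spherical degenerate series of any split group, and suggested that Arthur parameters govern such poles in general. For trivial $\tau$ and $\Theta$, our $q$ is the numerator in his formula, up to a constant. For general linear groups see \cite{MW89}, \cite{GS25}.

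In \cite{GS26}, the theorem of Franke \cite{F98} serves to interpret the identities. Here it is the main tool, and the proofs of Theorems \ref{A} and \ref{B} involve no local intertwining operators. Franke's filtration writes a polar coefficient in terms of Eisenstein series with smaller exponents. We show that only the series $E^\Sigma$ can occur. For each gap we then construct a Hecke operator which multiplies $E(f,s)$ by $s-s_0$, and which kills every $E^\Sigma$ that does not involve this gap. The idea of removing unwanted terms by central or Hecke operators goes back to the regularizations in \cite{KR94}, \cite{I01}.

We note two limits of our results. We do not identify $f_\Sigma$ with a section coming from the Weil representation, or with the section proposed in \cite{GS22}. Also, outside the hypotheses of Theorem \ref{C} we do not decide whether the order $c$ is attained.

\section{The constant terms of Eisenstein series}\label{S2}

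Let $\CC$ be the set of irreducible cuspidal representations, unitary or not, of all the groups $\GL_k(\BA)$. For $\kappa\in\CC$, let $e(\kappa)$ be the real number for which $\kappa|\cdot|^{-e(\kappa)}$ is unitary. A \emph{multiset} is a finitely supported function $B:\CC\to\BZ_{\ge0}$, and $\tilde B(\kappa)=B(\tilde\kappa)$.

A \emph{line} is a set $\{\kappa|\cdot|^j:j\in\BZ\}$, and a \emph{segment} is a finite interval in a line. Its \emph{center} is the mean of $e$ over it. We call it \emph{positive}, \emph{centered} or \emph{negative} according to the sign of the center. Segments with a given center are linearly independent as functions on $\CC$. By \cite{MW89}, segments correspond to the twists of discrete representations of general linear groups, and we use the same letter for both. The nonzero constant terms of such a representation come from cutting the segment into consecutive parts, in increasing order. A parameter $\psi$ gives a sum $m_\psi$ of centered segments.

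A \emph{datum} for $G_n$ is a list $\fd=(\Delta_1,\dots,\Delta_h;\psi')$, where the segments have centers $\nu_1\ge\dots\ge\nu_h\ge0$. It defines a standard parabolic subgroup $P_\fd$, and Eisenstein series $E_\fd(f,z)$ attached to $\times_j\Delta_j|\cdot|^{z_j}\rtimes\CA^2(\psi')$. Let $\nu(\fd)\in\BR^n$ be the dominant vector defined by the $\nu_j$ and the block sizes of $P_\fd$, and put
$$
m(\fd)=\sum_j(\Delta_j+\tilde\Delta_j)+m_{\psi'}.
$$
Let $\CL(\fd)$ be the span of the forms $\delta(pE_\fd(f,z))$. Here $p\neq0$ is a polynomial such that $pE_\fd(f,z)$ is holomorphic at $0$, and $\delta$ is a differential operator with constant coefficients, evaluated at $z=0$. Replacing $p$ by a nonzero multiple does not change the span. By the functional equations, $\CL(\fd)$ does not depend on the order of segments with equal centers. Data for $\GL_k$ are defined in the same way, with no $\psi'$, no condition $\nu_h\geq 0$, and $m(\fd)=\sum\Delta_j$.

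Constant terms $\phi_Q$ are always normalized. An \emph{exponent} of an automorphic form means the real part $\lambda\in\BR^n$ of an exponent of one of its constant terms. Let $\lambda_+$ be the dominant vector closest to $\lambda$. Then $\|\lambda_+\|=\max\langle\lambda,\omega\rangle$, over dominant $\omega$ with $\|\omega\|\le1$. The \emph{height} $\mathrm{ht}(\phi)$ is the maximum of $\|\lambda_+\|$ over the exponents of $\phi$, with $\mathrm{ht}(0)=-\infty$.

\begin{thm}[Franke]\label{Fr}
Let $X$ be a set of dominant vectors which is closed downwards in the dominance order. Let $\phi$ be an automorphic form on $G_n$ or $\GL_k$, such that $\lambda_+\in X$ for all its exponents $\lambda$. Then $\phi\in\sum_{\nu(\fd)\in X}\CL(\fd)$.
\end{thm}

This is the surjectivity in \cite[Theorem 14]{F98}, with the function $T$ there chosen so that $X$ defines a step of the filtration. The discrete spectra of Levi subgroups are listed by \cite{MW89}, \cite{A13}. The theorem applies in particular to $X=\{\|\nu\|\le R\}$.

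Let $T_{v,j}$ be the spherical Hecke operator at $v$ whose Satake transform is the trace of the $j$-th power in the standard representation. Let $a_{v,j}(\kappa)$ be its eigenvalue on $\kappa\in\CC$. For a finite sum $T=\sum c_{v,j}T_{v,j}$, put $T(\kappa)=\sum c_{v,j}a_{v,j}(\kappa)$. The same expression $T$ makes sense on all our groups, and it is additive under parabolic induction.

\begin{lem}\label{He}
Fix a finite set $C\subset\CC$, a large finite set of places $S$, and $N\geq 1$. The Taylor expansions modulo $z^N$ of the functions $T(\kappa|\cdot|^z)$, $\kappa\in C$, can be prescribed arbitrarily, with $T$ supported outside $S$.
\end{lem}

\begin{proof}
We have $a_{v,j}(\kappa|\cdot|^z)=a_{v,j}(\kappa)q_v^{-jz}$. So we must show that the functions $(v,j)\mapsto a_{v,j}(\kappa)(j\log q_v)^i$ are linearly independent. Take a nontrivial relation, with coefficients $c_{\kappa,i}$. Among the $\kappa$ that occur, choose $\kappa_0$ with $e(\kappa_0)$ minimal. Multiply by $a_{v,j}(\tilde\kappa_0)q_v^{-js}\log q_v$ and sum over $v\notin S$ and $j$. This gives
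$$
\sum_{\kappa,i}c_{\kappa,i}\Big(-\frac{d}{ds}\Big)^i\frac{(L^S)'}{L^S}(s,\kappa\times\tilde\kappa_0)=0 .
$$
At $s=1$, the $L$-function has a simple pole if $\kappa=\kappa_0$. Otherwise it is holomorphic and nonzero there \cite{JS81}, \cite{Sh10}. The term for $\kappa_0$ with the largest $i$ then has a pole which nothing cancels.
\end{proof}

Put $\CA_m=\sum_{m(\fd)=m}\CL(\fd)$. Given finitely many forms $\delta(pE_\fd)$, choose $S$ and $N$ large, and let $C$ contain the supports of their multisets. If $T(\kappa'|\cdot|^z)\equiv\delta_{\kappa\kappa'}$ for $\kappa'\in C$, then $T$ acts on each form by the scalar $m(\fd)(\kappa)$. So, by Theorem \ref{Fr}, the space of automorphic forms is the direct sum of the $\CA_m$. Taking instead $T(\kappa'|\cdot|^z)\equiv\delta_{\kappa\kappa'}z$, we see that there is a well-defined linear operator $D_\kappa$ with
\begin{equation}\label{Dk}
D_\kappa\,\delta(pE_\fd)=\delta(\ell_\kappa\, pE_\fd),\qquad \ell_\kappa(z)=\sum_j\big(\Delta_j(\kappa)-\tilde\Delta_j(\kappa)\big)z_j .
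\end{equation}
On $\GL_k$ the same holds with $\ell_\kappa=\sum_j\Delta_j(\kappa)z_j$.

Let $Q$ be a standard parabolic subgroup of $G_n$. Applying the decomposition above to each general linear factor of its Levi part, we split $\phi_Q$ into \emph{components}, indexed by lists $(B_1,\dots,B_h)$ of multisets. Let $P_k$ be the maximal parabolic subgroup with Levi part $\GL_k\times G_{n-k}$. Let $\Supp(\phi)$ be the set of $B$ such that some $\phi_{P_k}$ has a nonzero $B$-component. By transitivity, if $\phi_Q$ has a nonzero component $(B_1,\dots,B_h)$, then $B_1+\dots+B_i\in\Supp(\phi)$ for all $i$.

Let $P=P_\fd$ and $Q$ have Levi parts $M$ and $L$. The general formula for the constant term \cite[\S6]{BL24} is
\begin{equation}\label{GL}
E_\fd(f,z)_Q=\sum_wE^Q\big(M(w,z)f_{P_w},wz\big).
\end{equation}
Here $w$ runs over the shortest representatives of $W_L\backslash W/W_M$. The parabolic subgroup $P_w\subset P$ has Levi part $M\cap w^{-1}Lw$, and $E^Q$ is the Eisenstein series relative to $L$.

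For dominant $\nu$, let $Q_\nu$ be the standard parabolic subgroup whose Levi part centralizes $\nu$. Let $\Psi_\nu(\phi)$ be the part of $\phi_{Q_\nu}$ with exponent $\nu$. If $\nu=\nu(\fd)$, then $E^{Q_\nu}(f,z)$ is holomorphic at $z=0$, since this point is on the unitary axis for the Levi part \cite[VI.2.1]{MW95}.

\begin{lem}\label{Ht}
Let $\phi$ be a finite sum of forms $\delta(pE_\fd(f,z))$, all with $\nu(\fd)=\nu$.

1. We have $\mathrm{ht}(\phi)\le\|\nu\|$. Moreover $\Psi_{\nu'}(\phi)=0$ if $\nu'\ne\nu$ and $\|\nu'\|\ge\|\nu\|$.

2. $\Psi_\nu(\phi)$ is the sum of the forms $\delta(pE^{Q_\nu}(f,z))$. If it vanishes, then $\mathrm{ht}(\phi)<\|\nu\|$.

3. For $Q=P_\fd$, a term of \eqref{GL} has exponent $\nu$ at $z=0$ only if $w\nu=\nu$ and $wMw^{-1}=M$.
\end{lem}

\begin{proof}
Denote by a subscript $Q$ the orthogonal projection on $\mathfrak a_Q^*$. The term $w$ in \eqref{GL} has exponents $\lambda=(w\nu+w\mu)_Q$, where $\mu$ is an exponent along $P_w$ of a square-integrable form on $M$. By Langlands' criterion \cite[I.4.11]{MW95}, $w\mu$ is a nonpositive combination of positive roots, and $(w\mu)_Q\ne0$ unless $P_w=P$. Let $\omega$ be dominant with $\|\omega\|\le1$. The same then holds for $\omega_Q$, and
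$$
\langle\lambda,\omega\rangle\le\langle w\nu,\omega_Q\rangle\le\|\nu\| .
$$
If equality holds, then $w\nu=\|\nu\|\omega_Q$ is dominant, and so $w\nu=\nu$. Consequently $Q\subset Q_\nu$, the element $w$ lies in the Levi part of $Q_\nu$, and $\lambda_{Q_\nu}=\nu$. Part 1 follows. We also see that every exponent of height $\|\nu\|$ comes from $\Psi_\nu(\phi)$, and that only $w=1$ contributes to $\Psi_\nu(\phi)$. This is part 2. In part 3, we get $w\nu=\nu$ and then $(w\mu)_Q=0$. So $P_w=P$, that is, $wMw^{-1}\subset M$.
\end{proof}

For a multiset $B$, let $\mathcal N_B\subset\CA_B$ be the sum of the spaces $\CL(\fd)$, over the general linear data which consist of negative segments with sum $B$.

\begin{prop}\label{CT}
The constant term of $E_\fd(f,z)$ along $P_k$ is a finite sum of terms of the following kind. Each $\Delta_j$ is cut into consecutive, possibly empty, parts $\Delta_j',\Delta_j'',\Delta_j'''$, in increasing order. As a function on $\GL_k(\BA)$, the term is an Eisenstein series, with a meromorphic section, induced from the $\Delta_j'|\cdot|^{z_j}$, the $\tilde\Delta_j'''|\cdot|^{-z_j}$ and one space $\mathcal N_{B'}$. Its Laurent coefficients lie in the component
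\begin{equation}\label{Bsum}
B=\sum_j(\Delta_j'+\tilde\Delta_j''')+B' .
\end{equation}
\end{prop}

\begin{proof}
Apply \eqref{GL}. The signed permutation $w$ sends an initial part of each block into $\GL_k$, leaves a middle part in $G_{n-k}$, and sends the last part, dualized, into $\GL_k$. It also sends into $\GL_k$ the general linear factor of a constant term $\theta_{P_l}$, with $\theta\in\CA^2(\psi')$. It remains to show that the $B'$-component of $\theta_{P_l}$, as a function on $\GL_l(\BA)$, lies in $\mathcal N_{B'}$. By Langlands' criterion, its exponents satisfy $\lambda_1+\dots+\lambda_i<0$ for $1\le i\le l$. The first coordinate of $\lambda_+$ is $\max_i(\lambda_1+\dots+\lambda_i)/i$, which is therefore negative. Apply Theorem \ref{Fr} to $\GL_l$, with $X=\{\nu:\nu_1<0\}$.
\end{proof}

Note that $\tilde\Delta_j'''$, if nonempty, has center at most $-\nu_j$.

\section{Proof of Theorem \ref{A} when $(\tau,2y+1)$ is not good}\label{S3}

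The series is holomorphic on $\Re(s)=0$. Let $\Re(s_0)>0$, and assume that $(\tau,2s_0+b)$ is not a good pair. This includes all $s_0$ for which $2s_0$ is not an integer. Let $\Delta$ be the segment of $\Delta(\tau,b)|\cdot|^{s_0}$, and let $m$ and $\nu$ be the multiset and the vector of the datum $(\Delta;\psi)$.

Let $\phi$ be a polar coefficient of $E(f,s)$ at $s_0$. By Lemma \ref{Ht}, $\Psi_\nu(\phi)$ is a polar coefficient of the holomorphic section itself. So it is zero, and $\mathrm{ht}(\phi)<\|\nu\|$. By Theorem \ref{Fr}, $\phi$ lies in a sum of spaces $\CL(\fd)$ with $m(\fd)=m$ and $\|\nu(\fd)\|<\|\nu\|$. We show that there is no such $\fd$.

By our assumption, no multiset $m_{\psi'}$ meets the lines of $\Delta$ and $\tilde\Delta$. So the segments $\Delta_j$ of $\fd$ on these lines satisfy $\sum(\Delta_j+\tilde\Delta_j)=\Delta+\tilde\Delta$. Let $b_j$ be their lengths. Summing $1$ and $e(\kappa)^2$ over both sides gives $\sum b_j=b$ and
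$$
\sum_j\Big(b_j\nu_j^2+\frac{b_j^3-b_j}{12}\Big)=b\,\Re(s_0)^2+\frac{b^3-b}{12}.
$$
Since $\sum b_j^3\le b^3$, we get $\|\nu(\fd)\|^2\ge r\sum b_j\nu_j^2\ge rb\,\Re(s_0)^2=\|\nu\|^2$. Hence $\phi=0$. \qed

\section{Proof of Theorems \ref{A} and \ref{B} when $(\tau,2y+1)$ is good}\label{S4}

Let $m$ be the multiset of the datum $([u,y];\psi)$. Each $\Sigma$ defines a datum with the same multiset. Denote its vector by $\nu_\Sigma$ and its parabolic subgroup by $P_\Sigma$. The set of all free gaps gives $([u,y];\psi)$ itself.

Write $B(a)=B(\tau|\cdot|^a)$ for $a\in y+\BZ$. For a positive segment $\Gamma=[u',y']$, put $x'=\max(-u',u'-1)$, and call $(x',y']$ its \emph{interval}. For $a>0$, we have
\begin{equation}\label{skew}
\Gamma(a)-\Gamma(-a)=\mathbf 1_{(x',y']}(a).
\end{equation}
For a centered or negative segment, the left side is at most $0$. The intervals of the positive segments of $\Sigma$ are the connected components of $\overline\Sigma$.

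We say that $\phi\in\CA_m$ is \emph{of class} $\Sigma$ if every $B\in\Supp(\phi)$ satisfies the following conditions.
\begin{enumerate}
\item[(i)] The sum of $B(\kappa)e(\kappa)$, over $\kappa$ outside the line of $[u,y]$, is at most $0$.
\item[(ii)] $B(a)-B(-a)\le\mathbf 1_{\overline\Sigma}(a)$ for all $a>0$.
\item[(iii)] $B(a+1)\le B(a)$ for all $a\ge0$ with $a+1\ne u$.
\end{enumerate}
These forms make up a vector space, which increases with $\Sigma$.

\begin{lem}\label{class}
The elements of $\CL_\Sigma$ are of class $\Sigma$.
\end{lem}

\begin{proof}
By \eqref{Bsum}, $B$ is a sum of initial parts of the positive segments of $\Sigma$, one for each, and of centered or negative segments. This gives (i), and with \eqref{skew} it gives (ii). For (iii), note that a segment contributes positively to $B(a+1)-B(a)$ only if it begins at $a+1\geq 1$. Each of our segments begins at $u$ or at a nonpositive point.
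\end{proof}

\begin{prop}\label{strat}
If $\phi$ is of class $\Sigma$, then $\phi\in\sum\CL_{\Sigma'}$, the sum over $\Sigma'\subset\Sigma$ with $\|\nu_{\Sigma'}\|\le\mathrm{ht}(\phi)$. In particular,
\begin{equation}\label{drop}
\phi\in\CL_\Sigma,\ \ \Psi_{\nu_\Sigma}(\phi)=0\quad\Longrightarrow\quad\phi\in\sum_{\Sigma'\subsetneq\Sigma}\CL_{\Sigma'}.
\end{equation}
\end{prop}

\begin{proof}
By Theorem \ref{Fr} and Lemma \ref{Ht}, the height of a nonzero element of $\CA_m$ is one of the finitely many numbers $\|\nu(\fd)\|$, $m(\fd)=m$. We use induction on $R=\mathrm{ht}(\phi)$. Write $\phi$ as a sum of elements of spaces $\CL(\fd)$, with $m(\fd)=m$ and $\|\nu(\fd)\|\le R$. Call the collection of positive segments of $\fd$ its \emph{type}, and group the summands by type: $\phi=\sum\phi_{\mathfrak t}$.

Let $\mathfrak t=\{\Gamma_j\}$ be a type whose vector $\nu$ has norm $R$, and suppose that $\Psi_\nu(\phi_{\mathfrak t})\ne0$. By Lemma \ref{Ht}, this form lies in the component $(B_1,B_2,\dots)$, where $B_i$ is the sum of the $\Gamma_j$ with the $i$-th largest center. No other type contributes to this component of $\Psi_\nu(\phi)$. Hence all the nonempty sums $B_1+\dots+B_i$ lie in $\Supp(\phi)$.

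Apply (i) and (ii) to $\sum_j\Gamma_j$. We find that every $\Gamma_j=[u_j,y_j]$ lies on the line of $[u,y]$, and that the intervals $(x_j,y_j]$ are disjoint subsets of $\overline\Sigma$.

Suppose that $u_j\ge1$ and $u_j\ne u$. Let $B$ be the sum of the segments of $\mathfrak t$ whose center is at least that of $\Gamma_j$. None of them ends at $u_j-1$. So $B(u_j)>B(u_j-1)$, contrary to (iii). Thus, for each $j$, either $u_j=u$ or $u_j=-x_j$.

The multiset $m-\sum(\Gamma_j+\tilde\Gamma_j)$ is a sum of centered segments. This means that the formal sum
\begin{equation}\label{rem}
\psi+\partial[u,y]-\sum_j\partial\Gamma_j
\end{equation}
has nonnegative coefficients. For $x<a<y$, the coefficient of $(\tau,2a+1)$ is $\mathbf 1_J(a)$ minus the number of intervals with endpoint $a$. So these endpoints lie in $J$, and no two intervals share one. Therefore the intervals are the connected components of a union of gaps.

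If $u\le\frac12$ and $x_j=x$, then $u_j=u$. If $u\ge1$, the coefficient of $(\tau,2x+1)$ in $\psi+\partial[u,y]$ is $\mathbf 1_J(x)-1\leq 0$. So again $x_j=x$ forces $u_j=u$. Moreover, such a $j$ must exist if the first gap is frozen.

We have shown that the $\Gamma_j$ are the positive segments of some $\Sigma'\subset\Sigma$. Since parameters have no repeated pairs, \eqref{rem} determines the centered segments and the parameter of any datum of type $\mathfrak t$. Hence $\phi_{\mathfrak t}\in\CL_{\Sigma'}$.

Subtract all these $\phi_{\mathfrak t}$ from $\phi$. The remainder is of class $\Sigma$ by Lemma \ref{class}, and has height less than $R$ by Lemma \ref{Ht}. This completes the induction. The last statement follows from Lemmas \ref{class} and \ref{Ht}.
\end{proof}

Let $\Delta_1,\dots,\Delta_h$ be the segments of $\Sigma$. Denote by $\Phi_\Sigma(\phi)$ the component $(\Delta_1,\dots,\Delta_h)$ of $\phi_{P_\Sigma}$. Let $H_j=\log|\det g_j|$ on the $j$-th block of the Levi part. Let $W_\Sigma$ be the group of sign changes of the $z_j$ for which $\Delta_j$ is centered.

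\begin{lem}\label{Phi}
1. $\Phi_\Sigma$ vanishes on $\CL_{\Sigma'}$ unless $\Sigma\subset\Sigma'$.

2. Let $\phi\in\CL_\Sigma$ and $\nu=\nu_\Sigma$. Then $\Phi_\Sigma(\phi)=\sum_\alpha\Phi_\alpha H^\alpha$ is a polynomial in $H$ with coefficients in $I_\Sigma(0)$, and
\begin{equation}\label{avg}
|W_\Sigma|\,\Psi_\nu(\phi)=\sum_\alpha\partial_z^\alpha E^{Q_\nu}(\Phi_\alpha,z)\big|_{z=0}.
\end{equation}
\end{lem}

\begin{proof}
If $\Phi_\Sigma(\phi)\ne0$, then the sum of the positive segments of $\Sigma$ is zero or lies in $\Supp(\phi)$. Part 1 now follows from (ii) and Lemma \ref{class}.

For part 2, let $\phi=\delta(pE^\Sigma(f',z))$. The $\Delta_j$ are distinct. So Lemma \ref{Ht}(3) gives
\begin{equation}\label{Phif}
\Phi_\Sigma(\phi)=\sum_{w\in W_\Sigma}\delta\big(p(z)e^{\langle wz,H\rangle}M(w,z)f'\big),
\end{equation}
where the operators $M(w,z)$ are holomorphic at $0$. Thus
$$
\Phi_\alpha=\frac1{\alpha!}\sum_w\delta\big(p(z)(wz)^\alpha M(w,z)f'\big).
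$$
By Lemma \ref{Ht}(2) and the functional equations,
$$
|W_\Sigma|\Psi_\nu(\phi)=\sum_w\delta\big(p(z)E^{Q_\nu}(M(w,z)f',wz)\big).
$$
Expand $E^{Q_\nu}$ in powers of its second argument to get \eqref{avg}.
\end{proof}

For a gap $\gamma=(a,a']$, put $D_\gamma=D_{\tau|\cdot|^{a'}}$. By \eqref{Dk} and \eqref{skew}, $D_\gamma$ kills $\CL_\Sigma$ if $\gamma\not\subset\overline\Sigma$. If $\gamma$ lies in the interval of $\Delta_j$, then $D_\gamma$ multiplies $E^\Sigma$ by $z_j$. In particular, for every gap $\gamma$,
\begin{equation}\label{shift}
D_\gamma E_{-k}(f)=E_{-k-1}(f).
\end{equation}

\medskip
\noindent{\bf Proof of Theorem \ref{A}.} Put $\CF_i=\sum_{|\Sigma|\le i}\CL_\Sigma$. We claim that
\begin{equation}\label{filt}
E_{-k}(f)\in\CF_{c-k}\qquad(k\ge0).
\end{equation}
This is clear for $k=0$. For $k=1$ it follows from \eqref{drop}, since $\Psi_\nu(E_{-1}(f))=0$ as in Section \ref{S3}.

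Assume \eqref{filt} for some $k\ge1$. By \eqref{shift}, $E_{-k-1}(f)$ also lies in $\CF_{c-k}$. Write it as $\sum_{|\Sigma|\le c-k}\phi_\Sigma$, with $\phi_\Sigma\in\CL_\Sigma$. Let $|\Sigma|=c-k$, and choose a free gap $\gamma\notin\Sigma$. The operator $D_\gamma$ kills $\CL_\Sigma$ and preserves each $\CL_{\Sigma'}$. So Lemma \ref{Phi}(1) gives
$$
\Phi_\Sigma(\phi_\Sigma)=\Phi_\Sigma(E_{-k-1}(f))=\Phi_\Sigma(D_\gamma E_{-k}(f))=0 .
$$
By \eqref{avg} and \eqref{drop}, $\phi_\Sigma\in\CF_{c-k-1}$. This proves \eqref{filt}. Hence $E_{-k}(f)=0$ for $k>c$. Together with Section \ref{S3}, this proves the theorem. \qed

\medskip
The next proposition is the reason that no derivatives appear in Theorem \ref{B}.

\begin{prop}\label{nolog}
Let $k=c-|\Sigma|$. Then the polynomial $\Phi_\Sigma(E_{-k}(f))$ is constant in $H$.
\end{prop}

\begin{proof}
Denote it by $\Phi$. By \eqref{filt} and Lemma \ref{Phi}, $\Phi$ is a polynomial of the form \eqref{Phif}, and
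\begin{equation}\label{van}
\Phi_\Sigma(E_{-k-1}(f))=0 .
\end{equation}
Suppose that $\Delta_j$ is positive, and let $\gamma$ be a gap in its interval. By \eqref{Phif}, we have $\partial\Phi/\partial H_j=\Phi_\Sigma(D_\gamma E_{-k}(f))$. This is zero by \eqref{shift} and \eqref{van}.

Suppose now that $\Delta_j$ is centered. Put $B=\sum_i\Delta_i$. Define a linear function $\beta$ on multisets by
$$
\beta(B')=B'(y)\ \text{ if }\Delta_j=[-y,y],\qquad \beta(B')=B'(-x)-B'(-x-1)\ \text{ if }\Delta_j=[-x,x].
$$
In the first case the other segments of $\Sigma$ end before $y$. In the second case $u=-x$, and the other segments contain $[-x-1,x+1]$. So $\beta(\Delta_i)=\delta_{ij}$, and $\beta(B)=1$.

Consider any expression $B=\Delta'+\sum\Gamma_i$, where $\Delta'$ is an initial part of $[u,y]$, possibly empty, and the $\Gamma_i$ are negative segments. We claim that $\beta(\Gamma_i)=0$ for all $i$, so that $\beta(\Delta')=1$.

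In the first case, a negative segment containing $y$ also contains $-y-1$, whereas $B(-y-1)=0$. In the second case, suppose that some $\Gamma_i$ begins at $-x$. Then $x>0$ and $\Gamma_i(x)-\Gamma_i(-x)=-1$. No summand contributes positively to $B(x)-B(-x)$, and this difference is zero. This is a contradiction. Hence all $\beta(\Gamma_i)\le0$. Since $\beta(\Delta')\le1=\beta(B)$, the claim follows.

Let $D$ be the combination of the operators $D_\kappa$ given by $\beta$, acting on the general linear group $\GL_l$ which carries $B$. Consider a term in Proposition \ref{CT} which contributes to the $B$-component of $E(f,s)_{P_l}$. By the claim, $D$ kills $\mathcal N_{B'}$, and $\beta(\tilde\Delta''')=0$, $\beta(\Delta')=1$. The Hecke operators which realize $D$ are additive under induction, so $D$ multiplies the term by $s-s_0$.

Thus $D$ takes the $B$-component of $E_{-k}(f)_{P_l}$ to that of $E_{-k-1}(f)_{P_l}$. Take the further constant term along $P_\Sigma$. On $\Phi$, the operator $D$ acts as $\sum_i\beta(\Delta_i)\partial/\partial H_i=\partial/\partial H_j$. By \eqref{van}, $\partial\Phi/\partial H_j=0$.
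\end{proof}

\noindent{\bf Proof of Theorem \ref{B}.} Put $D_\Sigma=\prod_{\gamma\in\Sigma}D_\gamma$. It kills $\CL_{\Sigma'}$ unless $\Sigma\subset\Sigma'$. It multiplies $E^\Sigma$ by a monomial $q_\Sigma(z)$ of degree $|\Sigma|$.

We first show that $q_\Sigma E^\Sigma(f',z)$ is holomorphic at $0$. Choose $p$ such that $pE^\Sigma(f',z)$ is holomorphic there. Let $\delta$ vanish on the ideal generated by $p$ in the ring of power series. By Lemma \ref{Ht}(2), $\Psi_{\nu_\Sigma}(\delta(pE^\Sigma))=0$. By \eqref{drop}, $D_\Sigma$ kills $\delta(pE^\Sigma)$, that is, $\delta(q_\Sigma pE^\Sigma)=0$. As this holds for all such $\delta$, the function $q_\Sigma pE^\Sigma$ is divisible by $p$. This proves the first assertion of the theorem.

By Proposition \ref{nolog}, we may define
\begin{equation}\label{fS}
f_\Sigma=\frac1{|W_\Sigma|}\Phi_\Sigma\big(E_{|\Sigma|-c}(f)\big)\in I_\Sigma(0).
\end{equation}
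By \eqref{filt} and Lemma \ref{Phi}(1), $\Phi_\Sigma$ kills all the more singular coefficients of $E(f,s)$. So the map $f\mapsto f_\Sigma$ is equivariant.

Let $0\le k\le c$, and write $E_{-k}(f)=\sum_{|\Sigma|\le c-k}\phi_\Sigma$, with $\phi_\Sigma\in\CL_\Sigma$. For $|\Sigma|=c-k$, we have $\Phi_\Sigma(\phi_\Sigma)=|W_\Sigma|f_\Sigma$. With $\nu=\nu_\Sigma$, \eqref{avg} and Lemma \ref{Ht}(2) give
$$
\Psi_\nu(\phi_\Sigma)=E^{Q_\nu}(f_\Sigma,0)=\Psi_\nu(E_0^\Sigma(f_\Sigma)).
$$
By \eqref{drop}, $\phi_\Sigma-E_0^\Sigma(f_\Sigma)\in\CF_{c-k-1}$. This proves \eqref{higher}, also for $k=0$.

Finally, apply $D_\Sigma$ to \eqref{higher}, with $k=c-|\Sigma|$. By \eqref{shift}, the left side becomes $E_{-c}(f)$. On the right, only $D_\Sigma E^\Sigma_0(f_\Sigma)=E^\Sigma_{-|\Sigma|}(f_\Sigma)$ survives. This is \eqref{first}. \qed

\section{Proof of Theorem \ref{C}}\label{S5}

Let $\phi\in\CA_m$ be a form on $G_n$. List the numbers $e(\kappa)$, each repeated $m(\kappa)\deg\kappa$ times. Let $\mu_m\in\BR^n$ consist of the $n$ smallest ones, in increasing order. Let $Q_m$ be the standard parabolic subgroup whose Levi part $L_m$ centralizes $\mu_m$, and let $\phi^-$ be the part of $\phi_{Q_m}$ with exponent $\mu_m$.

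The group $L_m$ has one general linear factor for each negative value of $e$ on $m$. By induction on the factors, $\phi^-$ is the component in which each factor carries all the members of $m$ with that value. We call $\phi$ \emph{principal} if $\phi^-$ has a nonzero Whittaker coefficient along $L_m$, for some generic character. A representation is principal if it contains a principal form.

\begin{lem}\label{eig}
Let $\xi\in\Theta$. At almost all places, $\xi^-$ is an eigenfunction of the spherical Hecke algebra of $L_{m_\psi}$.
\end{lem}

\begin{proof}
Fix a general linear factor, carrying the multiset $B$, and an operator $T_{v,j}$. By Lemma \ref{He}, choose $T$ such that, to high order in $z$, $T(\kappa|\cdot|^z)$ equals $a_{v,j}(\kappa|\cdot|^z)$ for $\kappa$ in $B$, and vanishes for the other $\kappa$ in $m_\psi$. The members of $B$ occur in no other factor, and in the dual of no general linear factor. So $T$, applied to $\xi$, induces $T_{v,j}$ on the chosen factor of $\xi^-$. But $T$ acts on $\xi$ by a scalar. The classical factor is then handled by additivity.
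\end{proof}

We prove part 1 by the Langlands-Shahidi method \cite{Sh10}. We use smooth sections. This is allowed because the Eisenstein series extends continuously to them \cite{L08}, and $K$-finite sections are dense.

Let $P=MN$ be the inducing parabolic subgroup, and let $m$ be the multiset of $([u,y];\psi)$. Let $\mu\in\BR^n$ consist of $u,u+1,\dots,y$, each repeated $r$ times, followed by $\mu_{m_\psi}$. Choose a vector $\xi$ in $\Delta(\tau,b)\otimes\Theta$ as follows. Take its constant term along the parabolic subgroup of $M$ with Levi part $\GL_r^b\times L_{m_\psi}$, keep the antidominant exponent, and take a Whittaker coefficient. Call the resulting functional $W$. Since $\Theta$ is principal, we may assume that $W(\xi)\ne0$. Let $S$ be a large finite set of places.

Only one term of \eqref{GL}, with $Q=Q_m$, has exponent $\mu_m$ at $s_0$. Indeed, a member $\tau|\cdot|^a$ of $[u,y]$ must go to the factor with value $a$ if $a<0$. It must be dualized and go to the factor with value $-a$ if $a>0$, and it must stay in the classical factor if $a=0$. So $w$ is the shortest element with $w\mu=\mu_m$. It inverts the roots $\alpha$ of $N$ with $\langle\mu,\alpha^\vee\rangle>0$.

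Take the Whittaker coefficient of this term along $L_m$, for a generic character compatible with that of $W$. Only the open Bruhat cell of $L_m$ contributes, and it adds the roots of $N$ with $\langle\mu,\alpha^\vee\rangle=0$. For $\Re(s)$ large, the value of the coefficient at a suitable Weyl element is therefore
\begin{equation}\label{Wh}
\int_{\bar N'(\BA)}W(f_s(\bar n))\chi(\bar n)\,d\bar n .
\end{equation}
Here $\chi$ is a unitary character, and $\bar N'\subset\bar N$ is generated by the roots $-\alpha$, for $\alpha$ in $N$ with $\langle\mu,\alpha^\vee\rangle\ge0$.

Choose $f_s$ spherical outside $S$. At the places of $S$, choose it supported in $P\bar N$, with $f_s(\bar n)=\varphi(\bar n)\xi$ for some $\varphi\in C_c^\infty(\bar N(F_S))$. For suitable $\varphi$, the places of $S$ contribute a nonzero constant to \eqref{Wh}. By Lemma \ref{eig}, the formulas of Gindikin-Karpelevich and Casselman-Shalika compute the contribution of the other places.

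To state the result, put $t=s-s_0$. Let $\varrho=\wedge^2$ in the symplectic tower, and $\varrho=\mathrm{Sym}^2$ in the orthogonal one. Let $a<a'$ run over $u,\dots,y$. The adjoint action on the dual of $N$ gives the following partial $L$-functions $L^S(\sigma)$:
\begin{gather*}
L^S(a+i+t,\tau\times\rho),\qquad(\rho,d)\in\psi,\quad i=\tfrac{1-d}{2},\dots,\tfrac{d-1}{2};\\
L^S(a+a'+2t,\tau\times\tau);\qquad L^S(2a+2t,\tau,\varrho).
\end{gather*}
Let $\sigma_0\in\frac12\BZ$ be the value of the argument $\sigma$ at $t=0$. Each function contributes $L^S(\sigma)/L^S(\sigma+1)$ if $\sigma_0>0$, contributes $1/L^S(\sigma+1)$ if $\sigma_0=0$, and contributes $1$ if $\sigma_0<0$.

These $L$-functions are finite and nonzero at real points greater than $1$. At $1$ they are nonzero or have a simple pole \cite{JS81}, \cite{Sh10}. The values at $\frac12$ which occur are nonzero by hypothesis. So we only need to count the $L$-functions with a pole at $1$. Each adds $1$ to the order if $\sigma_0=1$, and subtracts $1$ if $\sigma_0=0$.

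For $k\in J$, the first family contributes
$$
\#\big([u,y]\cap[1-k,k+1]\big)-\#\big([u,y]\cap[-k,k]\big).
$$
Since $u+y>0$, this is $1$ if $-k<u\le k+1\le y$, and $0$ otherwise. The other two families contribute nothing if $u\ge1$. Let $u\le\frac12$. If $y\in\BZ$, then $L^S(s,\tau,\varrho)$ has no pole at $1$, and the second family contributes $(x+1)-x=1$. If $y\notin\BZ$, the second family contributes $(x+\frac12)-(x+\frac12)=0$, and the third contributes $1$, from $a=\frac12$.

So \eqref{Wh} has a pole of order exactly $c$ at $s_0$. By Theorem \ref{A}, its leading coefficient is a Whittaker coefficient of $E_{-c}(f)^-$. This proves part 1.

For part 2, let $\psi_0$ be the sum of the pairs $(\rho,1)$, over those $\rho$ which occur in $\psi$ with an odd number of odd integers $d$. By \cite{GRS11}, $\psi_0$ is the parameter of a globally generic cuspidal representation. We pass from $\psi_0$ to $\psi$ by steps $\psi'\mapsto\psi'+\partial[u,y]$, on various lines, of three kinds:
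\begin{itemize}
\item the segment $[1,y]$ replaces $(\rho,1)$ by $(\rho,2y+1)$;
\item the segment $[\frac12,y]$ adds one pair with even $d$;
\item the segment $[-x,y]$ adds two pairs.
\end{itemize}
We can do this without ever repeating a pair. Then, at each step, the datum of $\Sigma=\emptyset$ has no segments, and so $E_{-c}(f)$ is square-integrable by Theorem \ref{B}. By part 1, some irreducible summand of the space of these forms is principal. \qed

\section{Proof of Corollaries \ref{D} and \ref{E}}

\noindent{\bf Proof of Corollary \ref{D}.} The singularities lie on root hyperplanes \cite[Theorem 2.3]{BL24}. One which meets our domain has the form $\langle\underline s,\alpha^\vee\rangle=\sigma$, with $\alpha$ positive and $\Re(\sigma)\ge0$. Choose $w$ such that $w\alpha$ is simple. The operator $M(w,\underline s)$ is a product of rank one operators for roots other than $\alpha$, so it is holomorphic at a generic point of the hyperplane. By the functional equation, we may assume that $\alpha$ is simple.

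Write the series in stages, with the rank one series for $\alpha$ inside. The outer series converges on an open part of the hyperplane. So the order of the pole is at most that of the rank one series. If $\langle\underline s,\alpha^\vee\rangle$ is a multiple of $s_j$, apply Theorem \ref{A}. Otherwise the rank one series is induced from two Speh representations on a general linear group. If they have the same cuspidal representation, its poles are given by $p_{b_i,b_j}$, by \cite{GS25}. If not, the two segments lie on different lines. Every datum with the same multiset then subdivides them, and the argument of Section \ref{S3} shows that there is no pole. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{E}.} The exponents of each $\tau_v$ lie in $(-\frac12,\frac12)$, so $L^*(\frac12,\tau)\neq0$. By Theorems \ref{B} and \ref{C}, $\Theta_m$ is square-integrable and principal, with parameter $(1,1)+(\tau,2m)$. At each place, $[\frac12,m-\frac12]\rtimes1$ is a quotient of a standard module, and so has a unique irreducible quotient. Being semisimple, $\Theta_m$ is irreducible.

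For the series defining $\CR_\ell$, we have $[u,y]=[\frac12,\ell-\frac12]$, $x=-\frac12$ and $J=\{m-\ell-\frac12\}$. So $c=2$ if $2\ell>m$, and $c=1$ otherwise. These orders are attained, by Theorem \ref{C}. If $2\ell=m$, then $\Sigma=\emptyset$ gives the single segment $[-y,y]=\Delta(\tau,m)$, and \eqref{first} is our assertion.

Let $2\ell>m$. The second gap gives the segment $\Delta(\tau,m)|\cdot|^{\ell-\frac m2}$. By \eqref{first}, $\CR_\ell$ consists of residues of $E^{(m)}$ at $\ell-\frac m2$.

The first gap gives the segment $B=[\frac12,m-\ell-\frac12]$. All its members have positive exponent, so only the term $w=1$ in Proposition \ref{CT} contributes to the $B$-component. By \eqref{fS}, $f_\Sigma$ takes its values in the residues of the series attached to $[m-\ell+\frac12,\ell-\frac12]\rtimes\Theta_{m-\ell}$.

These residues, like the elements of $\Theta_\ell$, are iterated residues of the series attached to $\tau|\cdot|^{z_1}\times\dots\times\tau|\cdot|^{z_\ell}\rtimes1$ at $(\ell-\frac12,\dots,\frac12)$. By Corollary \ref{D}, the only singular hyperplanes through this point are $z_i-z_{i+1}=1$ and $z_\ell=\frac12$, and they are simple. So the order of the residues is immaterial, and $f_\Sigma$ takes its values in $\Theta_\ell$. By \eqref{first}, $0\ne\CR_\ell\subset\CR_{m-\ell}$.

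Finally, $\CR_{m-\ell}$ is square-integrable by Theorem \ref{B}, and is a quotient of
$$
[\tfrac12,m-\ell-\tfrac12]\times[\tfrac12,\ell-\tfrac12]\rtimes1 .
$$
The two segments are not linked. So their product is irreducible at each place \cite[I.9]{MW89}, and its Langlands data have positive exponents. As above, $\CR_{m-\ell}$ is irreducible, and hence equals $\CR_\ell$. This also settles the case $2\ell<m$. \qed

\end{document}
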